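\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fr}{\mathfrak r}
\newcommand{\balpha}{\boldsymbol \alpha}
\newcommand{\bbeta}{\boldsymbol \beta}
\newcommand{\bomega}{\boldsymbol \omega}

\begin{document}

\title[Exterior products of $S$-units]{A superexponential lower bound for the\\ exterior product of $S$-units}
\author{Claude}
\date{Autonomous unpublished manuscript}
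\subjclass[2020]{11R27, 11G50, 11H06, 15A75}
\keywords{Weil height, exterior product, root discriminant}

\begin{abstract}
We prove that the exterior product of $q \ge 2$ independent $S$-units in a number field of degree $d$ has $l^1$-norm at least
$(cd/q)^{q/8}$, where $c > 0$ is absolute. The exponent $1/8$ cannot be replaced by a number larger than $1$. We also show that
the exponential lower bound conjectured by F.~Rodriguez Villegas has the correct order only in fields that contain a subfield of
bounded index and bounded root discriminant. The main step is a power saving in the exponent of the known estimates for the size
of a set of small projective height. It comes from Frobenius congruences and a reverse Minkowski inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field of degree $d$ over $\Q$. For a place $v$ of $k$ let $d_v$ be the local degree, and let $\|\ \|_v$ be
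the absolute value in $v$ that restricts to one of the standard absolute values on $\Q$. For $\alpha$ in $k^{\times}$ put
\begin{equation*}
\ell_v(\alpha) = d_v \log \|\alpha\|_v,
\end{equation*}
so that the product formula reads $\sum_v \ell_v(\alpha) = 0$. The {\it projective height} of a finite, nonempty set
$A \subseteq k^{\times}$ is
\begin{equation*}
h(A) = \frac{1}{d} \sum_v \max_{\alpha \in A} \ell_v(\alpha).
\end{equation*}
It does not depend on the field containing $A$, it is unchanged if $A$ is multiplied by a nonzero scalar, and it does not increase
if $A$ is replaced by a subset. The Weil height of $\alpha$ is $h(\alpha) = h(\{1, \alpha\})$. If $F$ is a number field of degree
$f$ and discriminant $D$, its {\it root discriminant} is $\rd(F) = |D|^{1/f}$. Throughout the paper $c$ and $C$ denote positive
absolute constants which may change from one occurrence to the next. The constants implied by $\ll$ and $\gg$ are also absolute.

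Fix a finite set $S$ of places that includes the archimedean ones. To an $S$-unit $\alpha$ we attach the vector
$\balpha = (\ell_v(\alpha))_{v \in S}$, which satisfies $\|\balpha\|_1 = 2d\,h(\alpha)$. Given multiplicatively independent
$S$-units $\alpha_1, \alpha_2, \dots , \alpha_q$, we write
\begin{equation}\label{omega}
\bomega = \balpha_1 \wedge \balpha_2 \wedge \cdots \wedge \balpha_q.
\end{equation}
Thus $\|\bomega\|_1$ is the sum of the absolute values of the $q \times q$ minors of the matrix $X$ whose columns are
$\balpha_1, \balpha_2, \dots , \balpha_q$. Akhtari and Vaaler \cite{AV} treat this number as a height on subgroups, and bound it
from above and below by products of Weil heights. Rodriguez Villegas conjectured that for units it grows at least exponentially
with $q$. Our first result shows that it is much larger than this unless $q$ is comparable to $d$.

\begin{theorem}\label{thm1}  There is an absolute constant $c > 0$ such that, for every number field $k$, every $S$, and all
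multiplicatively independent $S$-units $\alpha_1, \alpha_2, \dots , \alpha_q$ with $q \ge 2$, we have
\begin{equation}\label{main}
\|\balpha_1 \wedge \balpha_2 \wedge \cdots \wedge \balpha_q\|_1 \ge \Bigl(\frac{cd}{q}\Bigr)^{q/8}.
\end{equation}
\end{theorem}

Only the value of the exponent in (\ref{main}) can be improved. Suppose that $k$ contains a field $F$ of unit rank $q \ge 2$, and
let $\alpha_1, \dots , \alpha_q$ be fundamental units of $F$. Then
\begin{equation}\label{example}
\|\bomega\|_1 = [k : F]^q (q+1) \Reg(F) \le \bigl(K\,[k : F]\bigr)^q \le (Kd/q)^q,
\end{equation}
where, by the class number formula and Landau's bound for the residue of the zeta function, $K$ depends only on an upper bound
for $\rd(F)$. So $K$ is constant when $F$ runs through an infinite class field tower. If $[k : F]$ is also bounded, then
(\ref{example}) is merely exponential in $q$. Our second result says that exponential size occurs in no other fields.

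\begin{theorem}\label{thm2}  Let $\bomega$ be as in {\rm (\ref{omega})}, with $2 \le q \le d$. Assume that
$\|\bomega\|_1 \le \Omega^q$, where $\Omega \ge 1$. Then $k$ has a subfield $F$ such that
\begin{equation*}
[k : F] \le C \Omega^8 \quad\text{and}\quad \log \rd(F) \le C \Omega^8.
\end{equation*}
\end{theorem}

If $\|\bomega\|_1$ is small, the group generated by $\alpha_1, \dots , \alpha_q$ contains a large set of small projective height.
We will therefore deduce both theorems from results about such sets. An estimate of Loher and Masser \cite{LM}, recalled in
section 2, gives
\begin{equation}\label{linear}
\log |A| \le 2d\,h(A) + \log\bigl(68 d^2\bigr).
\end{equation}
This corresponds to the fact that the dimension of a linear series on a curve is at most its degree. In a function field the
linear dependence on $d\,h(A)$ cannot be improved, as the polynomials of given degree show. In a number field it can.

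\begin{theorem}\label{thm3}  Every finite, nonempty set $A \subseteq k^{\times}$ satisfies
\begin{equation*}
\log |A| \le C \bigl(d\,h(A)^{7/6} + (\log 2d)^2\bigr).
\end{equation*}
\end{theorem}

When $h(A)$ is not small we use the following analogue of Castelnuovo's bound for the genus of a projective curve.

\begin{theorem}\label{thm4}  Let $A \subseteq k^{\times}$ be finite and nonempty. Let $F$ be the field generated by the ratios of
elements of $A$, and let $f = [F : \Q]$. Then
\begin{equation*}
\log |A| \, \log \rd(F) \le C f \bigl(1 + h(A)\bigr)^2.
\end{equation*}
\end{theorem}

For two-element sets a sharper inequality between height and discriminant is due to Silverman \cite{Sil}. Fr\k{a}czyk, Harcos and
Maga \cite{FHM} bound the number of elements of prescribed size in terms of the discriminant when the degree is fixed, and the
analogy with linear series is developed by van der Geer and Schoof \cite{GS}. What matters for us in Theorem \ref{thm4} is that
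$C$ does not depend on the degree.

\section{The conjecture of Rodriguez Villegas}

The conjecture appears in the appendix to \cite{CFS}. It sharpens a question of Bertrand \cite{Ber}. We give the form for pure
wedges that is discussed in \cite[section 2]{AV}.

\begin{conjecture}\label{conj}  There are absolute constants $c_0 > 0$ and $c_1 > 1$ such that
\begin{equation}\label{RV}
\|\balpha_1 \wedge \balpha_2 \wedge \cdots \wedge \balpha_q\|_1 \ge c_0 c_1^q
\end{equation}
for all multiplicatively independent units $\alpha_1, \alpha_2, \dots , \alpha_q$ in any number field.
\end{conjecture}

The case $q = 1$ is Lehmer's problem, and the case of maximal rank is a theorem of Zimmert \cite{Zim}. Work of Pohst \cite{Poh}
covers totally real fields. Friedman and Skoruppa \cite{FS}, and Chinburg, Friedman and Sundstrom \cite{CFS}, treat certain
groups that contain all the relative units of an extension. At the other end of the range one can use the lower bounds for products
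of heights due to Amoroso and David \cite{AD1} and to Amoroso and Viada \cite{AVi}; see \cite{AD2} for this approach. Combined
with \cite[Theorem 1.2]{AV}, those bounds lead to inequalities of the shape (\ref{main}) when $q \le d^{1-\varepsilon}$, but they
do not reach ranks proportional to $d$. As far as we know, (\ref{main}) is new when $q = d^{1 - o(1)}$ and $q = o(d)$.

For large $q$ an exponential bound can be had by counting. Loher and Masser \cite{LM} proved that, for each algebraic number
$\theta \not= 0$ and each $H \ge 0$,
\begin{equation}\label{LM}
\bigl|\{\alpha \in k : h(\theta\alpha) \le H\}\bigr| \le 68 d^2 e^{2dH}.
\end{equation}
(Their constant is $68 d \log d$ if $d \ge 2$, and $17$ if $d = 1$.) They also used their estimates to bound products of heights
from below. The next lemma applies the same idea to $\bomega$.

\begin{lemma}\label{lemLM}  For $q \ge 1$ we have $\|\bomega\|_1 \ge 2^q / \bigl(200 d^2 \sqrt{q}\bigr)$.
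\end{lemma}

\begin{proof}  It is shown in \cite[section 6]{AV}, by means of theorems of Reisner and McMullen, that the set of $y$ in $\R^q$
with $\|Xy\|_1 < 1$ has volume at least $2^q/(q!\,\|\bomega\|_1)$. By Blichfeldt's theorem there is a point $y$, which we may take
in $\Q^q$, such that $\|X(n + y)\|_1 < q$ for at least $(2q)^q/(q!\,\|\bomega\|_1)$ points $n$ in $\Z^q$. Choose a value $\theta$
of $\prod_i \alpha_i^{y_i}$. Then
\begin{equation*}
\|X(n + y)\|_1 = 2d\,h\bigl(\theta \alpha_1^{n_1} \cdots \alpha_q^{n_q}\bigr),
\end{equation*}
so by (\ref{LM}) there are at most $68 d^2 e^q$ such points. Now use $q! \le e\sqrt{q}\,(q/e)^q$.
\end{proof}

Theorem \ref{thm1} gives $\|\bomega\|_1 \ge (3/2)^q$ when $q \ge 2$ and $d/q$ exceeds an absolute constant, and Lemma
\ref{lemLM} gives $\|\bomega\|_1 \gg (3/2)^q$ otherwise. So (\ref{RV}) holds for $q \ge 2$. But a linear estimate such as (\ref{LM})
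can only produce a fixed base $c_1$, whereas the base in Theorem \ref{thm1} tends to infinity with $d/q$. By Theorem \ref{thm2},
for $q \ge 2$ the inequality (\ref{RV}) holds with $c_0 = 1$ and {\it any} prescribed $c_1$, unless $k$ has a subfield whose index
and root discriminant are bounded in terms of $c_1$.

We do not settle the case $q = 1$. Nor do we treat elements of the exterior power that are not pure wedges, or Bertrand's question
about the Euclidean norm when $q = 2$. We have not tried to optimize the exponents $1/8$ and $7/6$.

Here is the idea behind Theorem \ref{thm3}. Let $A$ be large and let $h = h(A)$ be small. We lift each $\alpha$ in $A$ to the
vector $(\alpha, \alpha^{p_1}, \dots , \alpha^{p_{20}})$, where the $p_j$ are primes of size about $h^{-4/5}$. Sums of about
$1/h$ such vectors are short and mostly distinct. By section 3 the lattice that they generate has a dense sublattice, and in
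section 4 this density is spread by multiplication to a whole ideal of the ambient algebra. In section 5 we show that such an
ideal cannot be dense, because of the congruences that Dobrowolski \cite{Dob} introduced into Lehmer's problem.

\section{A reverse Minkowski inequality}

For a nonzero Euclidean lattice $L$ let $\tau(L)$ be the least value of $(\det L')^{1/\rank L'}$ over the nonzero sublattices
$L' \subseteq L$. The minimum is attained, since only finitely many sublattices have determinant below a given bound. We need the
following form of the reverse Minkowski theorem.

\begin{theorem}\label{thmRM}  Let $0 < \eta \le 1$ and $r > 0$. If a lattice $L$ of rank at most $N$ has at least $e^{\eta N}$
points of norm at most $r\sqrt{N}$, then $\tau(L) \ll r \eta^{-3/2}$.
\end{theorem}

The main theorem of Regev and Stephens-Davidowitz \cite{RS} gives a bound of this kind with a factor $\log N$, which we cannot
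afford. The proof below is theirs, with Pisier's regular ellipsoid in place of their estimate for the Gaussian measure of a convex
body. It incorporates an induction of Shapira and Weiss \cite{SW} and an observation of Bobkov \cite{Bob}. We write $\gamma$ for
standard Gaussian measure.

\begin{lemma}\label{lempos}  There is an absolute constant $C_1 \ge 1$ with the following property. For every symmetric convex body
$V \subseteq \R^n$ of volume $1$ there exists $T$ in $SL_n(\R)$ such that $\gamma(tTV) \ge e^{-C_1 n/t}$ for all $t \ge C_1$.
\end{lemma}

\begin{proof}  By Pisier's theorem \cite[Corollary 7.16]{Pis} there are an absolute constant $C_0 \ge 1$ and an ellipsoid $E$ such
that, for every $u \ge 1$, each of the bodies $V$ and $E$ is covered by at most $e^{C_0 n/u}$ translates of $u$ times the other.
After applying an element of $SL_n(\R)$ we may assume that $E$ is a ball of radius $\rho$. Comparing volumes with $u = 1$ shows that
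$\rho \gg \sqrt{n}$.

If $R \le t\rho$, the ball of radius $R$ is covered by at most $\exp(C_0 nR/t\rho)$ translates of $tV$. This ball has measure at
least $1 - n/R^2$, and by Anderson's inequality no translate of $tV$ has larger measure than $tV$. We use two values of $R$. The
value $R = t\rho/(2C_0 n)$ requires only one translate, and gives $\gamma(tV) \ge 1 - (C_2 n/t)^2$ with $C_2$ absolute. This is
enough if $t \ge 2C_2 n$. The value $R = \sqrt{2n}$ is allowed once $t$ exceeds an absolute constant, and gives
$\gamma(tV) \ge \frac12 e^{-Cn/t}$. This is enough if $t < 2C_2 n$.
\end{proof}

Let $V(L)$ be the Voronoi cell of $L$ in its real span. Fix $t \ge C_1$ and put $g(L) = \gamma(tV(L))$.

\begin{lemma}\label{lemvor}  If $L$ has rank $n$ and $\tau(L) \ge 1$, then $g(L) \ge e^{-C_1 n/t}$.
\end{lemma}

\begin{proof}  We use induction on $n$. Suppose first that $\tau(L)$ is attained at a sublattice $L'$ of rank less than $n$. Let
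$L''$ be the projection of $L$ orthogonal to $L'$. Then $\tau(L') \ge 1$ and $\tau(L'') \ge 1$. The set $V(L') \times V(L'')$ is a
fundamental domain for $L$, while $V(L)$ consists of the shortest points in each coset of $L$. Hence $g(L) \ge g(L') g(L'')$, and
the inductive hypothesis applies.

Otherwise we may shrink $L$ until $\tau(L) = \det L = 1$. The lattices in $\R^n$ with this property form a compact set, so we may
assume that $L$ minimizes the continuous function $g$ on that set. By the first case we may also assume that every nonzero
sublattice of smaller rank has determinant greater than $1$. This condition is open, so $T \mapsto g(TL)$ has a local minimum at
the identity of $SL_n(\R)$. Writing $V = V(L)$, we have
\begin{equation*}
g(TL) = \Bigl(\frac{t^2}{2\pi}\Bigr)^{n/2} \int_V \max_{y \in L} \exp\bigl(-\tfrac12 t^2 |T(x - y)|^2\bigr)\, dx,
\end{equation*}
and $\gamma(tTV)$ is the same expression with only the term $y = 0$. If $x$ is interior to $V$, the maximum occurs at $y = 0$ for
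all $T$ close to the identity. Both integrands are uniformly Lipschitz in $T$ near the identity. By dominated convergence the two
functions have the same derivative there, and so this derivative is zero.

Let $H$ be a symmetric matrix of trace zero. The function $u \mapsto \gamma(te^{uH}V)$ is log-concave by the theorem of
Cordero-Erausquin, Fradelizi and Maurey \cite{CFM}. As it is stationary at $u = 0$, it is largest there. By the polar decomposition,
$g(L) \ge \gamma(tTV)$ for every $T$ in $SL_n(\R)$. Now apply Lemma \ref{lempos}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmRM}]  By scaling we may assume that $\tau(L) = 1$. As $V = V(L)$ is symmetric, we have
\begin{equation*}
1 = \sum_{y \in L} \gamma(ty + tV) \ge g(L) \sum_{y \in L} e^{-t^2|y|^2/2} \ge \exp\bigl(-C_1 N/t + \eta N - \tfrac12 t^2 r^2 N\bigr).
\end{equation*}
The choice $t = 2C_1/\eta$ gives $\eta^3 \le 4C_1^2 r^2$.
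\end{proof}

\section{Large sets of small height, I}

In this section and the next, $F$ is a number field of degree $f$ and discriminant $D$, and $B \subseteq F^{\times}$ is a finite
set that contains $1$. The letter $\sigma$ runs over the $f$ embeddings of $F$ in $\C$. Let $\fa$ be the fractional ideal generated
by $B$, and let $b_{\sigma} = \max_{\beta \in B} |\sigma\beta|$. Then
\begin{equation*}
f h(B) = \sum_{\sigma} \log b_{\sigma} - \log N\fa.
\end{equation*}
For each positive integer $n$ we define a Euclidean norm on $F \otimes \R$ by
\begin{equation*}
\|x\|_{(n)}^2 = \frac{1}{f} \sum_{\sigma} |\sigma x|^2\, b_{\sigma}^{-2n}.
\end{equation*}
If $\fc$ is a nonzero integral ideal and $x$ is a nonzero element of $\fc\fa^n$, then
\begin{equation}\label{normbound}
\|x\|_{(n)} \ge \prod_{\sigma} \bigl(|\sigma x|\, b_{\sigma}^{-n}\bigr)^{1/f} \ge (N\fc)^{1/f} e^{-n h(B)}.
\end{equation}
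With respect to the norm $\sqrt{f}\,\|\ \|_{(n)}$ we have
\begin{equation}\label{detideal}
\det \fc\fa^n = |D|^{1/2}\, N\fc\; e^{-nf h(B)}.
\end{equation}
In a Euclidean space of dimension $m$, a ball of radius $R$ contains at most $(1 + 2R/\varepsilon)^m$ points at mutual distance
at least $\varepsilon$. So if the $\Q$-span of $B$ has dimension $m_0$, then (\ref{normbound}) gives
\begin{equation}\label{packing}
\log |B| \le m_0 \log\bigl(1 + 2e^{h(B)}\bigr) \le 2m_0\bigl(1 + h(B)\bigr).
\end{equation}

Now let $p_0 = 1$, and let $p_1, \dots , p_J$ be distinct odd primes, where $J \ge 0$. We work in the algebra $F^{J+1}$, which has
dimension $N = (J+1)f$ over $\Q$. For $\beta$ in $B$ put
\begin{equation*}
\widetilde{\beta} = \bigl(\beta^{p_0}, \beta^{p_1}, \dots , \beta^{p_J}\bigr).
\end{equation*}
By a {\it monomial of degree $n$} we mean a product of $n$ elements $\widetilde{\beta}$. Let $M_n$ be the additive group generated
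by the monomials of degree $n$. We make $M_n$ a Euclidean lattice by setting
\begin{equation*}
|x|_n^2 = f \sum_{j = 0}^J \|x_j\|_{(np_j)}^2 \quad\text{for $x = (x_0, x_1, \dots , x_J)$.}
\end{equation*}
If $\xi$ is a monomial of degree $n$, then $\xi M_1 \subseteq M_{n+1}$, and $|\xi x|_{n+1} \le |x|_1$ for all $x$ in
$F^{J+1} \otimes \R$. We write $m_j$ for the dimension of the $\Q$-span of $\{\beta^{p_j} : \beta \in B\}$, and $m = \min_j m_j$.
The next two lemmas require that
\begin{equation}\label{distinct}
\text{the $N$ vectors $u_{j, \sigma} = \bigl(\sigma\beta^{p_j}\bigr)_{\beta \in B}$ are pairwise nonproportional.}
\end{equation}

The first lemma follows Castelnuovo's method of separating points by products of linear forms. Partitions into independent sets
are used for the same purpose by Nagel and Trok \cite{NT}.

\begin{lemma}\label{lemspan}  If {\rm (\ref{distinct})} holds and $n \ge 2N/m$, then the monomials of degree $n$ span $F^{J+1}$.
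\end{lemma}

\begin{proof}  For fixed $j$, the absolute Galois group of $\Q$ permutes the $f$ vectors $u_{j, \sigma}$ transitively and preserves
linear independence. Select $m_j$ independent vectors among them. A subspace of dimension $i$ contains at most $i$ members of each
conjugate of this selection. Averaging over the conjugates, we find that it contains at most $if/m_j$ of the $f$ vectors. Hence it
contains at most $iN/m$ of all the vectors in (\ref{distinct}).

Fix one of the $N$ vectors, say $u$. The others are nonzero modulo $u$, and a subspace of dimension $i \ge 1$ in the quotient
contains the images of at most $(i+1)N/m \le in$ of them. By the Rado--Horn theorem \cite{Hor} they can be divided into $n$ sets,
each of which is linearly independent modulo $u$. For each set choose a linear form that vanishes on the set but not at $u$. The
product of these forms has degree $n$, and vanishes at every vector in (\ref{distinct}) except $u$. As $u$ was arbitrary, the
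matrix of values of the monomials has rank $N$.
\end{proof}

For a subset $\J \subseteq \{0, 1, \dots , J\}$ let $F^{\J}$ be the ideal of elements $x$ with $x_j = 0$ for all $j \notin \J$.

\begin{lemma}\label{lemspread}  Assume that {\rm (\ref{distinct})} holds and $n \ge 2N/m$. Then there is a nonempty set $\J$ such that
$M_{n+1} \cap F^{\J}$ spans $F^{\J}$ and
\begin{equation*}
\det\bigl(M_{n+1} \cap F^{\J}\bigr) \le \tau(M_1)^{f|\J|}.
\end{equation*}
\end{lemma}

\begin{proof}  Put $\tau = \tau(M_1)$, and let $L \subseteq M_1$ be a sublattice at which this minimum is attained. Call a subspace
$W \subseteq F^{J+1}$ {\it dense} if it is spanned by $M_{n+1} \cap W$ and $\det(M_{n+1} \cap W) \le \tau^{\dim W}$. The zero subspace
is dense. We claim that if $W$ is dense and $\xi$ is a monomial of degree $n$, then $W + \Q\xi L$ is dense.

Let $L' = L \cap \xi^{-1}W$, and let $x^1, \dots , x^i$ extend a basis of $L'$ to a basis of $L$. Write $y^1, \dots , y^i$ for their
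components orthogonal to $L'$. Since $\det L' \ge \tau^{\rank L'}$, the parallelepiped spanned by $y^1, \dots , y^i$ has volume
$\det L/\det L' \le \tau^i$. A basis of $M_{n+1} \cap W$, together with $\xi x^1, \dots , \xi x^i$, is a basis of $W + \Q\xi L$ made
up of points of $M_{n+1}$. Its determinant is unchanged if each $\xi x^l$ is replaced by $\xi y^l$. Multiplication by $\xi$ does
not increase lengths, so this determinant is at most $\tau^{\dim W + i}$. The claim follows.

Therefore the sum of the spaces $\Q\xi L$, over all monomials $\xi$ of degree $n$, is dense. By Lemma \ref{lemspan} this sum is the
ideal generated by $L$, and every nonzero ideal has the form $F^{\J}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]  We may assume that $|A| \ge 2$. Divide $A$ by one of its elements to obtain a set $B$ that
contains $1$ and generates $F$. Then (\ref{distinct}) holds with $J = 0$. Put $\nu = \log |B|$ and $h = h(B)$. The elements of $B$
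lie in $M_1$ and have norm at most $\sqrt{f}$. By Theorem \ref{thmRM},
\begin{equation*}
\log \tau(M_1) \le C + \tfrac32 \log^+(f/\nu).
\end{equation*}
Let $n = \lceil 2f/m \rceil$. As $M_{n+1} \subseteq \fa^{n+1}$, Lemma \ref{lemspread} and (\ref{detideal}) give
\begin{equation*}
\tfrac12 \log \rd(F) \le \log \tau(M_1) + (n+1)h \le C + \tfrac32 f/\nu + 4fh/m.
\end{equation*}
By (\ref{packing}) we have $1 \le f/m \le 2f(1+h)/\nu$. Hence each term on the right is $\ll f(1+h)^2/\nu$.
\end{proof}

\section{Large sets of small height, II}

We keep the notation of section 4 and assume from now on that
\begin{equation}\label{standing}
B = -B, \qquad h(B) \le h \le \tfrac{1}{2000}, \qquad |B| \ge h^{-5}.
\end{equation}
We abbreviate $\|\ \|_{(1)}$ to $\|\ \|$ and write $\langle\ ,\ \rangle$ for its inner product. The first lemma is a version of the
discriminant argument used to prove the equidistribution of small points.

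\begin{lemma}\label{lemcap}  For each $y$ in $F$, fewer than $h^{-2}$ elements $\beta$ of $B$ satisfy
$\langle \beta, y \rangle > 2\sqrt{h}\,\|y\|$.
\end{lemma}

\begin{proof}  Suppose that $\beta_1, \dots , \beta_n$ are distinct elements with this property, where $n \ge h^{-2}$. Their mean
$\mu$ satisfies $\|\mu\|^2 > 4h$. Put $r = 1 - h$. For $z$ and $w$ in the closed unit disk we have
\begin{equation*}
|z - w| \le |1 - z\overline{w}| \le r^{-1/2} |1 - rz\overline{w}|.
\end{equation*}
Fix $\sigma$ and let $z_i = \sigma\beta_i/b_{\sigma}$. Then
\begin{equation*}
\sum_{i, j} \log |1 - rz_i\overline{z}_j| = -\sum_{l = 1}^{\infty} \frac{r^l}{l} \Bigl|\sum_i z_i^l\Bigr|^2
	\le -rn^2 |\sigma\mu|^2\, b_{\sigma}^{-2}.
\end{equation*}
Each term with $i = j$ is at least $\log h$. Therefore
\begin{equation*}
\sum_{i \not= j} \log |z_i - z_j| \le \tfrac12 n^2 \log(1/r) + n \log(1/h) - rn^2 |\sigma\mu|^2\, b_{\sigma}^{-2}.
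\end{equation*}
By (\ref{normbound}) the average of the left side over $\sigma$ is at least $-n^2 h$. Thus
\begin{equation*}
r\|\mu\|^2 \le h + \tfrac12 \log(1/r) + h^2 \log(1/h) \le 2h,
\end{equation*}
which contradicts $\|\mu\|^2 > 4h$.
\end{proof}

Next we show that long sums of elements of $B$ are mostly distinct. Let $s = \lfloor 1/(2000h) \rfloor$.

\begin{lemma}\label{lemsums}  Assume that $J \le 20$. There is a set $\Sigma \subseteq M_1$ with $|\Sigma| \ge |B|^{s/4}$ whose
elements $x$ have distinct coordinates $x_0$ and satisfy
\begin{equation}\label{short}
\sum_{j = 0}^J \|x_j\|_{(p_j)}^2 \le 100 s.
\end{equation}
\end{lemma}

\begin{proof}  Choose $\beta_1, \dots , \beta_s$ independently and uniformly from $B$, and put
$x = \widetilde{\beta}_1 + \cdots + \widetilde{\beta}_s$. The summands have mean zero, because $B = -B$ and the $p_j$ are odd.
So the left side of (\ref{short}) has expectation at most $21s$, and (\ref{short}) holds with probability at least $3/4$.

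By (\ref{normbound}) we have $\|\beta_i\|^2 \ge e^{-2h} > 0.8$. For $l \not= i$, Lemma \ref{lemcap} shows that the expectation of
$\langle \beta_i, \beta_l \rangle^2$ is at most $4h + 2h^{-2}/|B| \le 5h$. Hence $\langle \beta_i, x_0 - \beta_i \rangle$ has mean
zero and variance at most $5sh \le 1/400$. By Chebyshev's inequality, $\langle \beta_i, x_0 \rangle < 1/2$ with probability less
than $0.03$. Call a tuple {\it good} if (\ref{short}) holds and $\langle \beta_i, x_0 \rangle \ge 1/2$ for at least half of the
indices $i$. By Markov's inequality, at least half of all tuples are good.

For a good tuple we have $2\sqrt{h}\,\|x_0\| \le 20\sqrt{sh} < 1/2$. So, by Lemma \ref{lemcap}, at least half of its entries lie
in a set that depends only on $x_0$ and has fewer than $h^{-2}$ elements. Thus at most $2^s \bigl(h^{-2}|B|\bigr)^{s/2}$ good
tuples have a given value of $x_0$. Since $h|B|^{1/4} \ge h^{-1/4} > 4$, the number of values is at least
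\begin{equation*}
\tfrac12 \bigl(\tfrac12 h |B|^{1/2}\bigr)^s \ge |B|^{s/4}.
\end{equation*}
We form $\Sigma$ by choosing one good tuple for each value.
\end{proof}

We now bring in the congruences. For a prime $p$ let $\fr_p$ be the product of the prime ideals of $F$ that divide $p$. If $G$ is
a form of degree $n$ with integer coefficients, then $G(Y)^p - G(Y^p)$ is $p$ times a form of degree $np$ with integer coefficients.
Here $Y$ is a vector of variables, and $Y^p$ is the vector of their $p$-th powers. So for $x$ in $M_n$ and $1 \le j \le J$ we have
$x_0^{p_j} - x_j \in p_j \fa^{np_j}$. It follows that
\begin{equation}\label{frob}
x_0 = 0 \ \Longrightarrow\ x_j \in p_j \fa^{np_j}, \qquad\text{and}\qquad x_j = 0 \ \Longrightarrow\ x_0 \in \fr_{p_j} \fa^n.
\end{equation}

\begin{lemma}\label{lemmain}  There is an absolute constant $h_0 > 0$ with the following property. Assume {\rm (\ref{standing})} with
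$h \le h_0$ and $h(B) > 0$. Assume also that $\{\beta^p : \beta \in B\}$ generates $F$ for every prime $p < 1/h$. Then
$\log |B| \le f h^{7/6}$.
\end{lemma}

\begin{proof}  Suppose that $\log |B| > f h^{7/6}$. In what follows $h$ is assumed to be sufficiently small. Put $P = h^{-4/5}$, and
call a prime $p$ {\it suitable} if
\begin{equation*}
P \le p \le 2P \quad\text{and}\quad N\fr_p \ge p^{3f/4}.
\end{equation*}
Let $p_1, \dots , p_J$ be distinct suitable primes, where $0 \le J \le 20$. Condition (\ref{distinct}) holds. Indeed, each vector
$u_{j, \sigma}$ has a coordinate equal to $1$. For fixed $j$ the vectors are distinct by hypothesis, and for different $j$ they have
different projective heights $p_j h(B)$.

The set $\Sigma$ of Lemma \ref{lemsums} satisfies
\begin{equation}\label{entropy}
\log |\Sigma| \ge \tfrac14 s f h^{7/6} \gg N h^{1/6},
\end{equation}
and it lies in the ball of radius $10\sqrt{sN}$ in $M_1$. By Theorem \ref{thmRM},
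\begin{equation}\label{tau}
\tau(M_1) \ll \sqrt{s}\, h^{-1/4} \ll h^{-3/4}.
\end{equation}

Next we bound $m$ from below. For each $j$ the elements of $\Sigma$ have distinct coordinates $x_j$. For if $x \not= x'$ in $\Sigma$
and $x_j = x_j'$, then $j \ge 1$, and (\ref{short}), (\ref{frob}) and (\ref{normbound}) give
\begin{equation*}
20\sqrt{s} \ge \|x_0 - x_0'\| \ge P^{3/4} e^{-h} = h^{-3/5} e^{-h},
\end{equation*}
which is false. These coordinates lie in $\fa^{p_j}$ and in a space of dimension $m_j$. In the norm $\|\ \|_{(p_j)}$ they have
length at most $10\sqrt{s}$ and mutual distance at least $e^{-p_j h} \ge 1/e$. Hence
$|\Sigma| \le (1 + 20e\sqrt{s})^{m_j} \le h^{-m_j}$, and (\ref{entropy}) gives $m \gg N h^{1/6}/\log(1/h)$. So the integer
$n = \lceil 2N/m \rceil$ satisfies
\begin{equation}\label{cost}
(n+1) p_j h \ll h^{1 - 1/6 - 4/5} \log(1/h) = h^{1/30} \log(1/h)
\end{equation}
for $0 \le j \le J$. In particular $(n+1) p_j h \le 1$. By Lemma \ref{lemspread} and (\ref{tau}) there is a nonempty set $\J$ such
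that $\Lambda = M_{n+1} \cap F^{\J}$ spans $F^{\J}$ and
\begin{equation}\label{upper}
\det \Lambda \le \bigl(C h^{-3/4}\bigr)^{f|\J|}.
\end{equation}

We use this twice. First take $J = 0$. Then $\Lambda \subseteq \fa^{n+1}$, and (\ref{detideal}), (\ref{cost}) and (\ref{upper})
give $\rd(F) \ll h^{-3/2}$. Thus $\rd(F) \le P^2$. For every prime $p$ the ideal $p\fr_p^{-1}$ divides the different, and so
$p^f/N\fr_p$ divides $D$. Each unsuitable prime in $[P, 2P]$ therefore contributes more than $P^{1/4}$ to $\rd(F)$, and there are
fewer than eight such primes. Hence there exist $20$ suitable primes.

Now take $J = 20$. We bound $\det \Lambda$ from below. If $0 \notin \J$, then by (\ref{frob}) we have
$\Lambda \subseteq \bigoplus_{j \in \J} p_j \fa^{(n+1)p_j}$. From (\ref{detideal}) and (\ref{cost}) we get
\begin{equation*}
\det \Lambda \ge (P/e)^{f|\J|}.
\end{equation*}
If $0 \in \J$, write $|\J| = i + 1$. Then $\det \Lambda$ is the product of the determinants of the kernel and the image of the
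orthogonal projection $x \mapsto x_0$. By (\ref{frob}) the kernel lies in the direct sum of the $i$ ideals $p_j \fa^{(n+1)p_j}$ with
$0 \not= j \in \J$, and the image lies in $\fa^{n+1} \prod_{j \notin \J} \fr_{p_j}$. Since the primes are suitable, we find that
\begin{equation*}
\det \Lambda \ge e^{-f|\J|} P^{f(i + 3(20 - i)/4)} \ge \bigl(P^{20/21}/e\bigr)^{f|\J|},
\end{equation*}
where the last step uses $i \le 20$. In both cases (\ref{upper}) gives $h^{-16/21} \ll h^{-3/4}$. As $16/21 > 3/4$, this is
impossible for small $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]  Put $h = \max\{h(A), 1/d\}$. It suffices to prove the inequality with $h$ in place of
$h(A)$. If $h > \min\{h_0, 1/2000\}$ it follows from (\ref{packing}), so we assume the contrary.

For a nonempty subset $B \subseteq A$ let $f(B)$ be the degree of the field generated by the ratios of its elements. Choose $B$ so
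as to maximize $|B|\, h^{\log_2 f(B)}$. Then
\begin{equation}\label{subset}
\log |A| \le \log |B| + \log_2 d\, \log(1/h) \le \log |B| + 2(\log d)^2.
\end{equation}
After scaling we may assume that $1 \in B$. Let $F$ be the field generated by $B$, and let $f = f(B)$.

Suppose that $p < 1/h$ is prime and that the $p$-th powers of the elements of $B$ do not generate $F$. Then two distinct
embeddings $\sigma$ and $\sigma'$ of $F$ agree on these powers. So $\sigma\beta/\sigma'\beta$ is a $p$-th root of unity for each
$\beta$ in $B$, and it is constant on a subset $B'$ with $|B'| \ge |B|/p > h|B|$. The ratios of elements of $B'$ lie in the proper
subfield on which $\sigma = \sigma'$. Hence $f(B') \le f/2$, contrary to the choice of $B$.

Finally replace $B$ by $B \cup (-B)$, which changes neither the height nor the field. If $h(B) = 0$ then $B$ consists of roots of
unity and $|B| \le 2d^2$. If $|B| < h^{-5}$ then $|B| < d^5$. In the remaining case Lemma \ref{lemmain} gives
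$\log |B| \le d h^{7/6}$. The theorem now follows from (\ref{subset}).
\end{proof}

\section{Proof of Theorem \ref{thm1}}

A set of elements of small Weil height need not have small projective height. We use a change of density to find a large set of
$S$-units that does. The bound obtained is independent of $S$.

\begin{lemma}\label{lembox}  Assume that $\|\bomega\|_1 \le \Omega^q$, where $\Omega \ge 1$. Then the group generated by
$\alpha_1, \dots , \alpha_q$ contains a finite set $A$ such that
\begin{equation*}
\log |A| \ge q \quad\text{and}\quad h(A) \ll \frac{q\Omega}{d} \sqrt{\log(2\Omega + d/q)}.
\end{equation*}
\end{lemma}

\begin{proof}  Discard the places at which $X$ has a zero row. By a theorem of Lewis \cite{Lew} there are an invertible $q \times q$
matrix $T$, positive weights $w_v$, and unit vectors $u_v$ in $\R^q$, such that
\begin{equation*}
(Xy)_v = w_v\, u_v \cdot Ty \quad\text{for all $y$ in $\R^q$,}
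\end{equation*}
and such that $\sum_v w_v u_v u_v^{\mathsf T}$ is the identity matrix. Taking the trace gives $\sum_v w_v = q$. For a set $I$ of $q$
places let $w_I$ be the product of their weights, and let $U_I$ be the matrix of their vectors $u_v$. Since $|\det U_I| \le 1$, the
Cauchy--Binet formula gives
\begin{equation}\label{lewis}
\|\bomega\|_1 = |\det T| \sum_I w_I |\det U_I| \ge |\det T| \sum_I w_I (\det U_I)^2 = |\det T|.
\end{equation}

Put $\lambda = 10\Omega$. Call $v$ {\it light} if it is non-archimedean and $w_v \le (8\lambda)^{-2}$, and call it {\it heavy}
otherwise. There are at most $d + 64\lambda^2 q$ heavy places. For light places let $t_v = (4\lambda w_v)^{-1}$, so that
$t_v \ge 2$. For heavy places let $t_v = t$, where
\begin{equation*}
e^{t^2/2} = 2 + 2d/q + 128\lambda^2.
\end{equation*}
Let $E$ be the set of $z$ in $\R^q$ with $|u_v \cdot z| \le t_v$ for all $v$. By \v{S}id\'ak's inequality \cite{Sid}, $\gamma(E)$
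is at least the product of the measures of these slabs. The light places contribute at least
\begin{equation*}
\prod_v \bigl(1 - t_v^{-2}\bigr) \ge \exp\Bigl(-32\lambda^2 \sum_v w_v^2\Bigr) \ge e^{-q},
\end{equation*}
where $v$ runs over the light places. The heavy places contribute at least
\begin{equation*}
\bigl(1 - e^{-t^2/2}\bigr)^{d + 64\lambda^2 q} \ge e^{-q}.
\end{equation*}
Hence $\Vol(E) \ge (2\pi)^{q/2} e^{-2q}$, and by (\ref{lewis}) the set $\lambda T^{-1}E$ has volume at least $e^q$. By Blichfeldt's
theorem some translate of this set contains at least $e^q$ points $n$ of $\Z^q$. Let $A$ consist of the corresponding elements
$\alpha_1^{n_1} \cdots \alpha_q^{n_q}$.

On $A$ the function $\ell_v$ varies by at most $2\lambda w_v t_v$. At a light place this bound is $1/2$, while distinct values of
$\ell_v$ differ by at least $\log 2$. So $\ell_v$ is constant on $A$ unless $v$ is heavy. If $\alpha_0$ is any element of $A$, the
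product formula gives
\begin{equation*}
d\,h(A) = \sum_v \Bigl(\max_{\alpha \in A} \ell_v(\alpha) - \ell_v(\alpha_0)\Bigr) \le 2\lambda t \sum_v w_v = 2\lambda t q.
\end{equation*}
This proves the lemma.
\end{proof}

We divide the proof of Theorem \ref{thm1} into three ranges. Let $C_3$ be a large absolute constant.

First suppose that $2 \le q \le d^{3/10}$. By \cite[Theorem 1.2]{AV} there are multiplicatively independent $S$-units
$\beta_1, \dots , \beta_q$ such that
\begin{equation*}
\|\bbeta_1\|_1 \|\bbeta_2\|_1 \cdots \|\bbeta_q\|_1 \le q!\, \|\bomega\|_1,
\end{equation*}
and we number them in order of increasing height. Amoroso and David \cite{AD1} proved that any two multiplicatively independent
elements of $k$ satisfy $h(\beta_1) h(\beta_2) \gg d^{-1} (\log 3d)^{-C}$. Therefore $\|\bbeta_1\|_1 \|\bbeta_2\|_1 \gg d^{9/10}$,
and so $\|\bbeta_j\|_1 \gg d^{9/20}$ for $j \ge 2$. It follows that
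\begin{equation*}
\|\bomega\|_1 \ge \bigl(c\, d^{9/20}/q\bigr)^q \ge \bigl(c\, d^{3/20}\bigr)^q,
\end{equation*}
which implies (\ref{main}).

Next suppose that $d^{3/10} < q \le d/C_3$, and put $x = d/q$. Assume that $\|\bomega\|_1 \le x^{q/8}$. Lemma \ref{lembox}, with
$\Omega = x^{1/8}$, provides a set $A$ such that $\log |A| \ge q$ and $h(A) \ll x^{-7/8} \sqrt{\log x}$. By Theorem \ref{thm3},
\begin{equation*}
q \ll q\, x^{-1/48} (\log x)^{7/12} + (\log 2d)^2.
\end{equation*}
Since $x \ge C_3$, $d \ge C_3$ and $q > d^{3/10}$, this is false if $C_3$ is large enough. Hence $\|\bomega\|_1 > (d/q)^{q/8}$.

Finally suppose that $q > d/C_3$. Then Lemma \ref{lemLM} gives $\|\bomega\|_1 \gg 2^q q^{-5/2} \gg 1$. As $d/q$ is bounded, this
implies (\ref{main}) with a suitable constant $c$. The proof of Theorem \ref{thm1} is complete.

\section{Proof of Theorem \ref{thm2}}

By Theorem \ref{thm1} the ratio $x = d/q$ satisfies $1 \le x \ll \Omega^8$. Lemma \ref{lembox} provides a set
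$A \subseteq k^{\times}$ such that
\begin{equation*}
\log |A| \ge q \quad\text{and}\quad h(A) \ll x^{-1} \Omega \sqrt{\log 2\Omega}.
\end{equation*}
In particular,
\begin{equation}\label{last}
x\bigl(1 + h(A)\bigr)^2 \ll x + \Omega^2 \log 2\Omega \ll \Omega^8.
\end{equation}
Let $F$ be the subfield of $k$ generated by the ratios of elements of $A$, and let $f$ be its degree. From (\ref{packing}) we get
$q \le 2f\bigl(1 + h(A)\bigr)$, and therefore
\begin{equation*}
[k : F] = d/f \le 2x\bigl(1 + h(A)\bigr).
\end{equation*}
Theorem \ref{thm4} gives
\begin{equation*}
\log \rd(F) \ll (f/q)\bigl(1 + h(A)\bigr)^2 \le x\bigl(1 + h(A)\bigr)^2.
\end{equation*}
Both conclusions of Theorem \ref{thm2} now follow from (\ref{last}).

\end{document}
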